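\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{open}{Open Problem}
\theoremstyle{definition}
\newtheorem{DEF}[thm]{Definition}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\M{{\mathcal M}}
\def\E{{\mathcal E}}
\def\e{\varepsilon}
\def\Fb{\overline{F}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}
\title{Rigidity of the boundary layer tail}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study fully nonlinear uniformly elliptic equations with periodically oscillating coefficients and Dirichlet data, and we determine exactly when the homogenized boundary condition is continuous. It is continuous for all data if and only if the homogenized equation, restricted to each two dimensional plane, is one and the same Pucci equation up to a linear change of variables. We also show that homogenization holds in all smooth domains with almost everywhere irrational normal if and only if the homogenized equation is linear, and that a boundary version of the Alexandroff--Bakelman--Pucci estimate fails for \emph{every} nonlinear homogenized equation. On the other hand, every operator homogenizes in every analytic domain. The proofs rest on a rigidity principle for periodic half-space problems. In particular, a positively homogeneous equation in the half-plane is determined, up to a shear and a vertical dilation, by the limits at infinity of its periodic solutions. No convexity or differentiability of the operator is assumed.
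\end{abstract}

\maketitle

\section{Introduction}

Let $U\subset\R^d$, $d\geq2$, be a bounded domain and consider the oscillating Dirichlet problem
\begin{equation}\label{eqn: eps}
\left\{
\begin{array}{lll}
F(D^2u^\e,\tfrac{x}{\e})=0 & \hbox{ in } & U \vspace{1.5mm}\\
u^\e=g(\tfrac{x}{\e}) & \hbox{ on } & \partial U,
\end{array}\right.
\end{equation}
for a uniformly elliptic, positively $1$-homogeneous operator $F$, with $F$ and $g$ both $\Z^d$-periodic in the fast variable. In the interior the equation homogenizes to $\Fb(D^2\overline u)=0$. Blowing up at a boundary point with inner normal $\nu$ leads to the \emph{cell problem}
\begin{equation}\label{eqn: cell}
\left\{
\begin{array}{lll}
F(D^2v_{\nu,\tau},y+\tau)=0 & \hbox{ in } & P_\nu:=\{y\cdot\nu>0\} \vspace{1.5mm}\\
v_{\nu,\tau}=\psi(y+\tau) & \hbox{ on } & \partial P_\nu,
\end{array}\right.
\end{equation}
with $\psi=g$ and an arbitrary shift $\tau$. If $\nu$ is \emph{irrational}, meaning $\nu\notin\R\Z^d$, the bounded solution converges at infinity to a constant $\mu(\nu,\psi,F)$ independent of $\tau$, the \emph{boundary layer tail}. Let $\mathcal R(U)$ be the set of $x\in\partial U$ at which the inner normal $\nu_x$ is rational. The candidate for the limit of \eqref{eqn: eps} is
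\begin{equation}\label{eqn: hom}
\left\{
\begin{array}{lll}
\Fb(D^2\overline u)=0 & \hbox{ in } & U \vspace{1.5mm}\\
\overline u=\mu(\nu_x,g,F) & \hbox{ on } & \partial U\setminus\mathcal R(U).
\end{array}\right.
\end{equation}

\medskip

The rational directions raise two basic questions. The first is whether $\mu$ extends continuously to them. Feldman and Kim \cite{FK}, building on Choi and Kim \cite{CK}, proved that it does if $\Fb$ is linear or rotation invariant. They also proved that it does not for a Baire generic pair $(\psi,F)$, provided $d\geq3$ and $F$ is independent of $y$. Their proof of discontinuity perturbs the operator, so it does not say what happens for a given $F$.

The second question is how small $\mathcal R(U)$ has to be for homogenization to take place. When $\Fb$ is linear, zero surface measure is enough. For general $F$, Feldman \cite{Feldman} proved homogenization when the Hausdorff dimension of $\mathcal R(U)$ is below a threshold depending on the ellipticity. Zero measure would suffice if interior values of solutions of $\Fb=0$ were controlled by an integral norm of their boundary data. The existence of such a ``boundary ABP estimate'' is raised as an open question in \cite{Feldman} and again in \cite{FK}.

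\medskip

In this paper we classify the operators for which $\mu$ is continuous, and those for which sets of zero measure can be ignored. Both classifications come from an inverse problem. Given a translation invariant operator $G$ and periodic data $\phi$ on the boundary of a half-space, let $T_G(\phi)$ be the limit at infinity of the bounded solution. It was shown in \cite{FK} that the directional limits of $\mu$ at a rational direction have the form $T_G(m)$, where $G$ runs over two dimensional restrictions of $\Fb$. So one needs to know when two planar operators have the same functional $T_G$. The second question turns out to depend on knowing when $T_G(\phi)$ is the mean of $\phi$. The difficulty is that $T_G$ records only one number for each solution, and that this number is rarely computable.

\medskip

Let us describe informally how the equation is recovered. Suppose that $T_{G_1}=T_{G_2}$, and let $v_1,v_2$ be the solutions with the same smooth data. We add to the data an oscillation $k^{-2}\zeta(k\,\cdot)$ localized near a boundary point $z$. Its second derivatives are of order one, so it creates a boundary layer for the shifted operator $G_i(D^2v_i(z)+\cdot)$. The strong maximum principle then forces the two shifted operators to have the same tails. Repeating this argument, we match the points of the surface $\{G_1=0\}$ with points of $\{G_2=0\}$. Next we observe that the boundary Hessians of a periodic solution trace out a loop, two of whose coordinates have mean zero. The matching therefore has a mean value property on a large family of loops. This makes it a viscosity solution of a pair of elliptic inequalities \emph{in the space of matrices}, and we conclude that it is linear. The operator is never differentiated, which matters because $\Fb$ is in general only Lipschitz.

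\subsection{Main Results}

The precise assumptions on $F$ are those of \cite{FK} and are listed in Section~\ref{sec: operators}. We write $\M_d$ for the symmetric $d\times d$ matrices. For an orthonormal pair $\nu,\eta$, the restriction of $\Fb$ to their span is
\begin{equation}\label{eqn: restriction}
G_{\nu,\eta}(N):=\Fb\big(N_{11}\,\eta\otimes\eta+N_{12}(\eta\otimes\nu+\nu\otimes\eta)+N_{22}\,\nu\otimes\nu\big),\qquad N\in\M_2 .
\end{equation}

\begin{DEF}\label{def: axis}
Two operators $G_1,G_2$ on $\M_2$ are \emph{equivalent} if
\begin{equation}\label{eqn: equiv}
\{G_2=0\}=J^T\{G_1=0\}J\quad\hbox{ for some }\quad J=\begin{pmatrix}1&s\\0&t\end{pmatrix},\quad s\in\R,\ t>0 .
\end{equation}
A unit vector $\nu$ is an \emph{axis} of $\Fb$ if the operators $G_{\nu,\eta}$, $\eta\perp\nu$, are all equivalent.
\end{DEF}

The matrices $J$ in \eqref{eqn: equiv} are the linear automorphisms of the upper half-plane which fix its boundary pointwise. For $\kappa>0$ let
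$$\Sigma_\kappa:=\{N\in\M_2:\lambda_{\max}(N)+\kappa\,\lambda_{\min}(N)=0\}.$$
These are the zero sets of the planar Pucci operators, and $\kappa=1$ gives Laplace's equation. Our first theorem settles the question of continuity.

\begin{thm}\label{thm: main cont}
Let $d\geq2$.
\begin{enumerate}[(a)]
\item Let $\nu$ be rational. If $\nu$ is an axis of $\Fb$, then $\mu(\cdot,\psi,F)$ has a limit at $\nu$ for every $\psi\in C(\T^d)$. Otherwise the limit fails to exist for an open dense set of $\psi\in C(\T^d)$.
\item The tail $\mu(\cdot,\psi,F)$ extends continuously to $S^{d-1}$ for every $\psi\in C(\T^d)$ if and only if there is $\kappa>0$ such that each of the sets $\{G_{\nu,\eta}=0\}$ has the form $K^T\Sigma_\kappa K$ with $K=K(\nu,\eta)\in GL_2(\R)$.
\item If $d=2$ and the condition in (b) fails, then $\Fb$ has only finitely many axes. Hence, for a residual set of $\psi$, the tail is discontinuous at all but finitely many rational directions.
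\end{enumerate}
\end{thm}

Thus continuity for all data is a property of $\Fb$ alone, even though $\mu$ depends on the microstructure of $F$. The linear and the rotation invariant operators appear as two instances of one condition. Explicit examples are now easy to give. For almost every unit vector $e$, the equation
\begin{equation}\label{eqn: example}
\Delta u+(e\cdot D^2u\,e)^+=0
\end{equation}
has no rational axis, in any dimension (see Section~\ref{sec: cont}).

\medskip

We turn to the second question. We call the equation $\Fb=0$ \emph{linear} if $\{\Fb=0\}$ is a hyperplane.

\begin{thm}\label{thm: main null}
Suppose that the equation $\Fb=0$ is not linear.
\begin{enumerate}[(a)]
\item There are a bounded $C^\infty$ domain $U$ with $\mathcal R(U)$ of surface measure zero, a function $g\in C^\infty(\T^d)$ and a point $x_0\in U$ such that $u^\e(x_0)$ does not converge as $\e\to0$.
\item For every bounded $C^\infty$ domain $U$ and $x_0\in U$ there are $g_j\in C(\partial U)$, with $|g_j|\leq1$ and $|\supp g_j|\to0$, such that the solutions of $\Fb(D^2u_j)=0$ with data $g_j$ satisfy $\inf_j|u_j(x_0)|>0$.
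\item In every half-space there is a nonzero bounded solution of $\Fb(D^2w)=0$ which vanishes continuously on the boundary outside a closed set of measure zero.
\end{enumerate}
If the equation $\Fb=0$ is linear, then each of (a), (b) and (c) is false.
\end{thm}

By (b), no estimate $|u(x_0)|\leq C\|u\|_{L^\infty(\partial U)}^{1-s}\|u\|_{L^1(\partial U)}^{s}$ with $0<s\leq1$ can hold for a nonlinear equation, even in a ball and however close the equation is to Laplace's. A notion of smallness which does work for all operators is porosity (see Definition~\ref{def: porous}).

\begin{thm}\label{thm: main hom}
Let $U$ be a bounded $C^1$ domain such that $\mathcal R(U)$ is $\sigma$-porous, and let $g\in C(\T^d)$. Then \eqref{eqn: hom} has a unique bounded solution $\overline u$, and $u^\e\to\overline u$ locally uniformly in $U$. The hypothesis holds if $\partial U$ is real analytic, or more generally smooth with no tangent hyperplane of infinite order contact. It also holds if $U$ is convex and $\partial U$ has no open flat piece with rational normal.
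\end{thm}

For instance a solid torus of revolution about a rational axis is covered, although its boundary contains circles of rational points.

Theorems~\ref{thm: main cont} and~\ref{thm: main null} are derived from the following rigidity theorem. Here the half-space is $\{x_d>0\}$ and $T_G$ acts on $C(\T^{d-1})$.

\begin{thm}\label{thm: rigidity}
Let $G,G_1,G_2:\M_d\to\R$ be uniformly elliptic and positively $1$-homogeneous.
\begin{enumerate}[(a)]
\item If $d=2$, then $T_{G_1}=T_{G_2}$ if and only if $G_1$ and $G_2$ are equivalent.
\item If $d\geq2$, then $T_G(\phi)$ is the mean of $\phi$ for every $\phi$ if and only if the equation $G=0$ is linear.
\end{enumerate}
\end{thm}

Theorem~\ref{thm: main cont} covers the two situations left open in \cite{FK}, namely $d=2$ and $y$-dependent operators, in the sense that it decides the question for each individual $F$. We do not prove a Baire category statement in the space of $y$-dependent operators. By Theorem~\ref{thm: main cont}(a), this is now a question about interior homogenization only.

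\begin{open}
Is it true that $\Fb$ has no rational axis for a generic $F(M,y)$?
\end{open}

\subsection{Literature}

For linear systems in divergence form, homogenization of oscillating Dirichlet data in convex domains was proved by G\'erard-Varet and Masmoudi \cite{GVM}. The rates were improved by Armstrong, Kuusi, Mourrat and Prange \cite{AKMP}, and Zhuge \cite{Zhuge} treated domains of finite type. In that setting the tail is continuous, by Shen and Zhuge \cite{SZ} and by Feldman and Zhang \cite{FZ}. The latter paper also gives a nonlinear divergence form equation with a discontinuous tail.

\medskip

For fully nonlinear equations, Barles and Mironescu \cite{BM} studied the Dirichlet problem in half-spaces. Choi, Kim and Lee \cite{CKL} and Choi and Kim \cite{CK} studied the Neumann problem, and it is there that the multiscale analysis near rational directions originates. The Dirichlet problem in general domains was treated by Feldman \cite{Feldman} and, under a restriction on the ellipticity constants, by Lee and Yoo \cite{LY}. It is already observed in \cite{Feldman} that nonlinear tails typically differ from the mean; Theorem~\ref{thm: rigidity}(b) shows that no nonlinear equation is an exception. The work closest to ours is \cite{FK}. We rely on its formula for the directional limits of $\mu$, and Lemma~\ref{lem: ordered} below is essentially its argument for discontinuity. That argument compares two \emph{ordered} operators. The main point of Theorem~\ref{thm: rigidity}(a) is that no ordering is required.

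\medskip

Singular elliptic measures for linear non-divergence equations with variable coefficients were constructed by Modica, Mortola and Salsa \cite{MMS}. Such examples bear on the extremal operators, but not on an arbitrary nonlinear equation. The idea of amplifying one periodic solution whose tail differs from its mean is due to Wolff \cite{Wolff}, for the $p$-Laplacian; see also Llorente, Manfredi and Wu \cite{LMW} and Akman, Lewis and Vogel \cite{ALV}. Lemma~\ref{lem: amplify} is a version of this idea. Porosity is a known criterion for null sets in quasilinear potential theory, see Martio \cite{Martio}. Probing an equation with localized high frequency data goes back at least to Kohn and Vogelius \cite{KV}, in a problem where the whole Dirichlet-to-Neumann map is observed.

\subsection{Outline of the Paper}
Section~\ref{sec: prelim} collects known results and three lemmas on boundary behavior. In Section~\ref{sec: tails} we show that equality of tails propagates along boundary Hessians, and we study the loops formed by these Hessians. Theorem~\ref{thm: rigidity} is proved in Section~\ref{sec: rigidity} and Theorem~\ref{thm: main cont} in Section~\ref{sec: cont}. Sections~\ref{sec: hom} and~\ref{sec: null} contain the proofs of Theorems~\ref{thm: main hom} and~\ref{thm: main null}.

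\section{Preliminaries}\label{sec: prelim}

\subsection{Notation}
We write $x=(x',x_d)$, $P=\{x_d>0\}$ and $\T^n=\R^n/\Z^n$, and we identify $\partial P$ with $\R^{d-1}$. The mean of a periodic function is $\langle\phi\rangle$, and $|E|$ is the $(d-1)$-dimensional measure of a subset of $\T^{d-1}$ or of $\partial U$. We set $a^\pm=\max\{\pm a,0\}$. \emph{Homogeneous} always means positively $1$-homogeneous. The constants $C,c_0>0$ depend only on the dimension and the ellipticity constants, unless stated otherwise.

\subsection{Uniformly elliptic operators}\label{sec: operators}
We assume that $F:\M_d\times\T^d\to\R$ satisfies, for some $0<\lambda\leq\Lambda$,
\begin{enumerate}[(i)]
\item $\lambda\Tr N\leq F(M,y)-F(M+N,y)\leq\Lambda\Tr N$ whenever $N\geq0$;
\item $|F(M,y)-F(M,z)|\leq C_F(1+\|M\|)|y-z|$;
\item $F(tM,y)=tF(M,y)$ for $t>0$.
\end{enumerate}
Let $\E_d$ be the class of $y$-independent operators $G$ which satisfy (i) for some $\lambda,\Lambda$ and have $G(0)=0$. They are \emph{not} required to be homogeneous. The members of $\E_d$ with given ellipticity constants form a compact set for locally uniform convergence.

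Solutions are understood in the viscosity sense. The Dirichlet problem with bounded uniformly continuous data has a unique bounded solution in bounded $C^1$ domains and in half-spaces, and the comparison principle holds; see \cite[Section 2]{FK} and \cite{Feldman}. Let $\mathcal P^\pm$ be the Pucci operators, and let $S(U)$ be the class of continuous $w$ with
$$\mathcal P^-(D^2w)\leq0\leq\mathcal P^+(D^2w)\ \hbox{ in }U.$$
It contains the solutions of our equations, and the difference of any two solutions of the same equation \cite[Lemma 2.1]{FK}. In the rest of this section $U$ is a half-space or a bounded $C^1$ domain, and $w^*(z)=\limsup_{U\ni x\to z}w(x)$ for $z\in\partial U$. We use the following standard facts \cite{CC}.

\begin{enumerate}
\item[(S1)] The class $S$ is closed under locally uniform limits. It satisfies the Harnack inequality, the interior H\"older estimate, the strong maximum principle, Hopf's lemma and Liouville's theorem.
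\item[(S2)] If $w\in S(U)$ is bounded and $w^*\leq0$ on $\partial U$, then $w\leq0$.
\item[(S3)] There are $\beta>0$ and $r_0(U)>0$, with $r_0=\infty$ for a half-space, for which the following holds. If $z\in\partial U$, $r<r_0$, $w\in S(U\cap B_r(z))$ and $w^*\leq0$ on $\partial U\cap B_r(z)$, then $w(x)\leq C(|x-z|/r)^\beta\sup w^+$.
\item[(S4)] If $w\in S(P)$ is bounded and $\Z^{d-1}$-periodic, then it has a limit $w(\infty)$ as $x_d\to\infty$, called its \emph{tail}, and $|w(x)-w(\infty)|\leq C\|w\|_\infty e^{-c_0x_d}$.
\end{enumerate}
The last statement is \cite[Lemma 3.1]{FK}, whose proof uses only (S1) and (S2). It implies that tails converge along bounded, locally uniformly convergent sequences. Note also that if $w\geq0$ and $w\not\equiv0$ in (S4), then $w(\infty)\geq\min_{x_d=1}w>0$.

\subsection{Regularity in two dimensions}

\begin{thm}\label{thm: C2a}
Let $d=2$ and $G\in\E_2$. There is $\alpha\in(0,1)$, depending only on the ellipticity constants, such that the bounded solution of $G(D^2v)=0$ in $P$ with data $\phi$ satisfies
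$$\|v\|_{C^{2,\alpha}(\overline P)}\leq C\|\phi\|_{C^{2,\alpha}(\R)}.$$
\end{thm}

This combines Nirenberg's interior estimate \cite{Nirenberg}, as stated in \cite[Section 2.3]{FK}, with the pointwise $C^{2,\alpha}$ estimate at the boundary of Silvestre and Sirakov \cite[Theorem 1.2]{SS}. A version of the latter with no loss of exponent is in \cite{LZ}. One subtracts the Taylor polynomial at the nearest boundary point and applies the interior estimate. Neither result needs convexity.

\subsection{Results from homogenization theory}
The homogenized operator $\Fb$ belongs to $\E_d$ and is homogeneous, and locally uniform limits of solutions of $F(D^2u^\e,x/\e)=0$ solve $\Fb(D^2u)=0$; see \cite{Evans}. The next two theorems are proved in the references for H\"older data. They extend to continuous data by uniform approximation, since all quantities involved are $1$-Lipschitz in $\psi$ for the supremum norm.

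\begin{thm}[{\cite[Theorem 1.2]{Feldman}}]\label{thm: irrational}
Let $\psi\in C(\T^d)$. For irrational $\nu$,
$$\sup_{\tau}|v_{\nu,\tau}(R\nu)-\mu(\nu,\psi,F)|\to0\ \hbox{ as }R\to\infty,$$
and $\mu(\cdot,\psi,F)$ is continuous on the set of irrational directions.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1 and Section 4]{FK}}]\label{thm: directional}
Let $\psi\in C(\T^d)$, let $\xi\in\Z^d$ have coprime entries, and put $\nu=\xi/|\xi|$. Then
$$m_\psi(t):=\lim_{R\to\infty}v_{\nu,\,t\xi/|\xi|^2}(R\nu)$$
is continuous and $1$-periodic. The set of limit points of $\mu(\nu',\psi,F)$, as $\nu'\to\nu$ through irrational directions, is
$$\{T_{G_{\nu,\eta}}(m_\psi):\eta\perp\nu,\ |\eta|=1\}.$$
\end{thm}

\subsection{Boundary behavior}
The first lemma identifies the boundary values of a limit of oscillating solutions. Let $\e_k\to0$, and let $u_k\in C(\overline U)\cap S(U)$ be uniformly bounded and converge locally uniformly in $U$ to $u$. Let $z\in\partial U$ have inner normal $\nu$. Assume that, for a modulus of continuity $\omega$ and all large $k$,
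$$|u_k(x)-u_k(\tilde x)|\leq\omega(|x-\tilde x|/\e_k)\ \hbox{ for $x,\tilde x\in\partial U$ in a fixed neighborhood of $z$.}$$
If $z_k\to z$ in $\partial U$, the functions $u_k(z_k+\e_k\,\cdot)$ are equicontinuous on bounded sets by (S1) and (S3). We call their subsequential limits $W\in C(\overline{P_\nu})$ the \emph{blow-ups at $z$}.

\begin{lem}\label{lem: bdry values}
If there is $L\in\R$ such that $W(R\nu)\to L$ as $R\to\infty$, uniformly over all blow-ups at $z$, then $u(x)\to L$ as $x\to z$.
\end{lem}

\begin{proof}
Given $\delta>0$, fix $R$ with $|W(R\nu)-L|\leq\delta$ for all blow-ups. There is $r>0$ such that
$$|u_k(\tilde z+\e_kR\nu)-L|\leq2\delta\ \hbox{ for all $\tilde z\in\partial U\cap B_r(z)$ and all large $k$,}$$
since a sequence of counterexamples would produce a blow-up violating the choice of $R$. If $r$ is small and $k$ is large, $u_k(\cdot+\e_kR\nu)$ is defined on $\overline U\cap B_r(z)$. Applying (S3) and letting $k\to\infty$ gives $|u(x)-L|\leq2\delta+C'(|x-z|/r)^\beta$, with $C'$ depending on $\sup_k\|u_k\|_\infty$.
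\end{proof}

\begin{lem}\label{lem: growth}
For $\sigma\in(0,1)$ there is $\theta=\theta(\sigma,d,\lambda,\Lambda)\in(0,1)$ with the following property. Let $x\in U$, let $z$ be a nearest boundary point, and suppose that $r=|x-z|$ is small (depending on $U$; there is no restriction in a half-space). If $w\in S(U)$ is bounded and $w^*\leq0$ on $\partial U\cap B_{\sigma r}(\tilde z)$ for some $\tilde z\in\partial U\cap B_r(z)$, then
$$w(x)\leq\theta\sup_{U\cap B_{4r}(z)}w^+.$$
\end{lem}

\begin{proof}
Call the supremum $m$. By (S3), $w\leq m/2$ at a point of $U\cap B_{\sigma r}(\tilde z)$ whose distance to $\partial U$ is at least $c_0\sigma r$. Join this point to $x$ by a Harnack chain in $U\cap B_{4r}(z)$, with length depending only on $\sigma$ and $d$, and apply the Harnack inequality to $m-w$.
\end{proof}

\begin{DEF}\label{def: porous}
A set $E\subset\partial U$ is \emph{porous} if there are $\sigma,r_1>0$ such that, for all $z\in\partial U$ and $r<r_1$, some ball $B_{\sigma r}(\tilde z)$ with $\tilde z\in\partial U\cap B_r(z)$ is disjoint from $E$. A countable union of porous sets is \emph{$\sigma$-porous}.
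\end{DEF}

The closure of a porous set is porous. Points and compact subsets of $C^1$ hypersurfaces of $\partial U$ are porous.

\begin{lem}\label{lem: removable}
If $w\in S(U)$ is bounded and $w^*\leq0$ on $\partial U\setminus E$, where $E$ is $\sigma$-porous, then $w\leq0$.
\end{lem}

\begin{proof}
Fix $\delta>0$ and let $Z$ be the closure of $\{w^*>\delta\}$. Since $w^*$ is upper semicontinuous, $Z\subset\{w^*\geq\delta\}\subset E$. Suppose that $Z\neq\emptyset$. By Baire's theorem there is an open ball $B$ such that $Z\cap B$ is nonempty and porous. Choose $z_0\in Z\cap B$ with $w^*(z_0)>\delta$. Lemma~\ref{lem: growth} applies to $w-\delta$ at all points $x$ close to $z_0$, with one value of $\theta$. Letting $x\to z_0$ gives $w^*(z_0)-\delta\leq\theta(w^*(z_0)-\delta)$, a contradiction. So $w^*\leq\delta$ on $\partial U$, and we conclude by (S2).
\end{proof}

\section{Tails of Half-space Solutions with Periodic Boundary Conditions}\label{sec: tails}

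For $G\in\E_d$ and $\phi\in C(\T^{d-1})$, let $v_{G,\phi}$ be the bounded solution of $G(D^2v)=0$ in $P$ with data $\phi$, and let $T_G(\phi)=v_{G,\phi}(\infty)$. We write a matrix in blocks,
$$M=\begin{pmatrix}a&b\\b^T&c\end{pmatrix}=(p,c),\qquad p=(a,b)\in V:=\M_{d-1}\times\R^{d-1}.$$
By ellipticity, $\{G=0\}$ is the graph $\{c=\gamma_G(p)\}$ of a Lipschitz function with $\gamma_G(0)=0$, and $G>0$ below this graph. The solutions, and hence $T_G$, depend only on $\gamma_G$. For $p\in V$ we define the \emph{shifted operator}
$$G^p(M):=G\big((p,\gamma_G(p))+M\big).$$
It belongs to $\E_d$, has the ellipticity constants of $G$, and satisfies
$$\gamma_{G^p}(q)=\gamma_G(p+q)-\gamma_G(p),\qquad (G^p)^q=G^{p+q}.$$

\begin{lem}\label{lem: T}
Let $G\in\E_d$.
\begin{enumerate}[(i)]
\item $T_G$ is monotone, translation invariant and commutes with the addition of constants. Moreover $T_G(v_{G,\phi}(\cdot,h))=T_G(\phi)$ for all $h>0$.
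\item If $G_k\to G$ locally uniformly with common ellipticity constants, then $T_{G_k}(\phi)\to T_G(\phi)$.
\item If $G$ is homogeneous, then $T_{G^{tp}}(t\phi)=tT_{G^p}(\phi)$ for $t>0$.
\item If $G$ is homogeneous and $f\in C(\T^{d-1}\times\T^{d-1})$, then as $k\to\infty$ through the integers,
$$T_G\big(x'\mapsto f(x',kx')\big)\to T_G(\overline f),\quad\hbox{ where }\ \overline f(x')=T_G(f(x',\cdot)).$$
\end{enumerate}
\end{lem}

\begin{proof}
Parts (i)--(iii) follow from comparison, stability of viscosity solutions and (S4). For (iv), let $u$ be a subsequential limit of the solutions with data $f(x',kx')$. By homogeneity, their blow-ups at $z$ with $\e_k=1/k$ are translates of $v_{G,f(z,\cdot)}$. Lemma~\ref{lem: bdry values} shows that $u$ has boundary values $\overline f$. So $u=v_{G,\overline f}$, and the tails converge by (S4).
\end{proof}

\subsection{Propagation along boundary Hessians}
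The next proposition turns the global information in $T_G$ into local information.

\begin{prop}\label{prop: propagation}
Let $G_1,G_2\in\E_d$ satisfy $T_{G_1}=T_{G_2}$. Suppose that, for some $\phi$, both $v_i=v_{G_i,\phi}$ belong to $C^2(\overline P)$. For $z\in\partial P$ let $p_i(z)\in V$ be defined by $D^2v_i(z)=(p_i(z),\gamma_{G_i}(p_i(z)))$. Then
$$T_{G_1^{p_1(z)}}=T_{G_2^{p_2(z)}}\ \hbox{ for every }z\in\partial P.$$
\end{prop}

\begin{proof}
Suppose that the two functionals differ at a point $z_0$ on a function $\zeta$. The functions $L_i(z):=T_{G_i^{p_i(z)}}(\zeta)$ are continuous by Lemma~\ref{lem: T}(ii). After adding a constant to $\zeta$, and possibly exchanging the indices, we have
$$L_1>0>L_2\ \hbox{ on a small closed ball $B\subset\T^{d-1}$ centered at $z_0$.}$$
Let $\chi_k\in C(\T^{d-1};[0,1])$ equal $1$ on $B$ and $0$ at distance more than $1/k$ from $B$. Define
$$\phi_k(x')=\phi(x')+k^{-2}\chi_k(x')\zeta(kx'),\qquad w_{i,k}=k^2(v_{G_i,\phi_k}-v_i).$$
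The $w_{i,k}$ are periodic, belong to $S(P)$ and are bounded by $\|\zeta\|_\infty$. By hypothesis $w_{1,k}$ and $w_{2,k}$ have the same tail. Along a subsequence $w_{i,k}\to w_i$ locally uniformly in $P$, and $w_1(\infty)=w_2(\infty)$ by (S4).

We now find the boundary values of $w_i$. If $z_k\to z$ in $\partial P$, then $W_k(x)=w_{i,k}(z_k+x/k)$ is a viscosity solution of
$$G_i\big(D^2v_i(z_k+x/k)+D^2W_k\big)=0\ \hbox{ in }P.$$
Since $D^2v_i$ is continuous up to the boundary, every blow-up at $z$ is a bounded solution of $G_i^{p_i(z)}=0$. Its data is a translate of $\zeta$ if $z$ is interior to $B$, and is zero if $z\notin B$. By (S4) and Lemma~\ref{lem: bdry values}, $w_i$ has boundary value $L_i(z)$ in the first case and $0$ in the second.

The remaining boundary points form a $\sigma$-porous set, so Lemma~\ref{lem: removable} gives $w_1\geq0\geq w_2$. Neither function vanishes identically. Hence $w_1(\infty)>0>w_2(\infty)$, a contradiction.
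\end{proof}

\subsection{Boundary loops in the plane}
Now let $d=2$, so that $V=\R^2$. For $G\in\E_2$ and $\phi\in C^{2,\alpha}(\T)$, Theorem~\ref{thm: C2a} allows us to define the \emph{boundary loop}
$$\Gamma_{G,\phi}(x_1):=(\partial_{11}v_{G,\phi},\partial_{12}v_{G,\phi})(x_1,0).$$
Its first component is $\phi''$. It is the derivative of a periodic function, so
\begin{equation}\label{eqn: mean zero}
\langle\Gamma_{G,\phi}\rangle=0 .
\end{equation}
By Theorem~\ref{thm: C2a} and uniqueness, $\Gamma_{G,\phi}$ depends continuously, in the supremum norm, on $\phi\in C^{2,\alpha}$ and on $G$ with fixed ellipticity constants. For $t\neq0$ of either sign, $G_t:=t^{-1}G(t\,\cdot)$ has the ellipticity constants of $G$, and
\begin{equation}\label{eqn: loop scaling}
\Gamma_{G,t\phi}=t\,\Gamma_{G_t,\phi}.
\end{equation}

\begin{lem}\label{lem: loops}
Let $G\in\E_2$.
\begin{enumerate}[(a)]
\item If $\phi=\e\cos2\pi x_1$ with $\e>0$, then $|\Gamma_{G,\phi}|\leq C\e$ and $\langle\Gamma_{G,\phi}\otimes\Gamma_{G,\phi}\rangle\geq c_0\e^2I$.
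\item There is $\phi_0\in C^\infty(\T)$, depending only on the ellipticity constants, such that for all $t\neq0$ we have $\Gamma_{G,t\phi_0}(0)=(0,b)$ with $b/t\geq c_0$.
\item For every $p\in\R^2$ there is $\phi\in C^\infty(\T)$ with $\|\phi\|_{C^{2,\alpha}}\leq C|p|$ and $\Gamma_{G,\phi}(0)=p$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The upper bound is Theorem~\ref{thm: C2a}. By \eqref{eqn: loop scaling} and compactness of the class of operators, it suffices to take $\e=1$ and show that no nontrivial combination $s\,\partial_{11}v+t\,\partial_{12}v$ vanishes on $\partial P$. If one did, then $t\neq0$ and $s\,\partial_1v+t\,\partial_2v$ would be constant on $\partial P$. But $\partial_1v$ vanishes at the maximum and at the minimum of $\phi$, while $\partial_2v$ has opposite signs at these two points by Hopf's lemma.

\medskip

(b) By \eqref{eqn: loop scaling} we may take $t=1$. Fix a nonzero $\rho_1\in C_c^\infty((1,2))$ with $\rho_1\geq0$, and a smooth $\rho_2:\R\to[0,1]$ equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Let $w_1$ and $w_2$ be the bounded solutions in $P$ of $\mathcal P^-(D^2w_1)=0$ and $\mathcal P^+(D^2w_2)=0$ with data $\rho_1$ and $\rho_2$. Hopf's lemma gives $\partial_2w_1(0)>0$, so we can fix $\delta>0$ with $\partial_2(w_1-\delta w_2)(0)>0$.

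For $\ell$ large there is a smooth $\ell$-periodic function $\phi$ with $\phi'=\rho_1$ on $[-2,2]$ and $\phi'\geq-\delta$ everywhere. Let $v$ be the bounded solution of $G=0$ with data $\phi$. The bounded function $\partial_1v$ belongs to $S(P)$, as a limit of difference quotients. Since $\mathcal P^-(D^2(w_1-\delta w_2))\geq0$ and $\phi'\geq\rho_1-\delta\rho_2$, comparison gives $\partial_1v\geq w_1-\delta w_2$, with equality at the origin. Therefore $\partial_{12}v(0)\geq c_0$, while $\partial_{11}v(0)=0$. The rescaling $\ell^{-2}v(\ell\,\cdot)$ preserves the equation and the Hessian at the origin, so we may take $\phi_0=\ell^{-2}\phi(\ell\,\cdot)$.

\medskip

(c) Let $p=(a,b)\neq0$, and fix $\phi_1\in C^\infty(\T)$ with $\phi_1''(0)=1$. By (b) and compactness, there is $C_1$ such that the second component of $\Gamma_{H,\phi_0+s\phi_1}(0)$ is at least $c_0/2$ whenever $|s|\leq1/C_1$ and $H$ has the ellipticity constants of $G$. Write $\Gamma_{G,a\phi_1+t\phi_0}(0)=(a,b(t))$. Then $b(\cdot)$ is continuous, and \eqref{eqn: loop scaling} gives $b(t)/t\geq c_0/2$ for nonzero $t$ with $|t|\geq C_1|a|$. Hence $b(t)=b$ for some $t$ with $|t|\leq C_1|a|+2|b|/c_0$.
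\end{proof}

Combining part (c) with Proposition~\ref{prop: propagation} and Theorem~\ref{thm: C2a} gives the following.

\begin{cor}\label{cor: matching}
Let $G_1,G_2\in\E_2$ satisfy $T_{G_1}=T_{G_2}$. For each $(a,b)\in\R^2$ there is $\tilde b$, with $|\tilde b|\leq C|(a,b)|$, such that $T_{G_1^{(a,b)}}=T_{G_2^{(a,\tilde b)}}$.
\end{cor}

We also record the case of ordered operators, following \cite[Section 6]{FK}.

\begin{lem}\label{lem: ordered}
If $G_1,G_2\in\E_2$ satisfy $\gamma_{G_1}\leq\gamma_{G_2}$ and $T_{G_1}=T_{G_2}$, then $\gamma_{G_1}=\gamma_{G_2}$.
\end{lem}

\begin{proof}
Let $\phi$ be smooth. Then $v_{G_1,\phi}$ is a supersolution for $G_2$, so $v_{G_1,\phi}\geq v_{G_2,\phi}$. If these functions were not identical, their difference would be bounded below by a positive constant on $\{x_2=1\}$, by the strong maximum principle and periodicity. By comparison the tails would then differ. So the solutions coincide, and Lemma~\ref{lem: loops}(c) gives the claim.
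\end{proof}

\subsection{A mean value property in the space of matrices}
Let $G\in\E_2$ and let $\mathcal O\subset\R^2$ be open. We say that $f\in C(\mathcal O)$ has the \emph{mean value property for $G$} if, for each $p\in\mathcal O$,
\begin{equation}\label{eqn: mvp}
f(p)=\big\langle f(p+\Gamma_{G^p,\phi})\big\rangle\quad\hbox{ for $\phi=\e\cos2\pi x_1$ and all small $\e>0$.}
\end{equation}
Linear functions have this property by \eqref{eqn: mean zero}.

\begin{lem}\label{lem: mvp}
Let $f$ have the mean value property for $G$ in $\mathcal O$.
\begin{enumerate}[(a)]
\item If $\mathcal O=\R^2$ and $f$ is bounded, then $f$ is constant.
\item If $\mathcal O$ is $\R^2$, $\{a>0\}$ or $\{a<0\}$, and $f$ is homogeneous, then $f$ is linear.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Phi\in C^2$ touch $f$ from above at $p$, and let $\Gamma$ be the loop in \eqref{eqn: mvp}. By Taylor's formula and \eqref{eqn: mean zero},
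$$0\leq\langle\Phi(p+\Gamma)\rangle-\Phi(p)=\tfrac12\Tr\big(D^2\Phi(p)\langle\Gamma\otimes\Gamma\rangle\big)+o(\e^2).$$
By Lemma~\ref{lem: loops}(a), $c_0I\leq\e^{-2}\langle\Gamma\otimes\Gamma\rangle\leq CI$. Hence $\mathcal P^+(D^2\Phi(p))\geq0$ for the Pucci operator with constants $c_0,C$. The same argument applies from below. So $f\in S(\mathcal O)$ with these constants, and (a) is Liouville's theorem.

For (b), let $Q\subset\mathcal O$ be a closed sector of angle less than $\pi$, with the vertex $0$ removed. Let $l$ be the linear function which agrees with $f$ on the two edges of $Q$, and let $l_0$ be linear and positive on $Q$. By homogeneity $m=\max_Q(f-l)/l_0$ is attained. If $m>0$, then $f-l-ml_0$ is nonpositive in $Q$, vanishes at an interior point and is negative on the edges. This contradicts the strong maximum principle. So $f\leq l$ in $Q$, and likewise $f\geq l$. Overlapping sectors give the same $l$.
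\end{proof}

\section{Recovering the Equation from its Tails}\label{sec: rigidity}

This section proves Theorem~\ref{thm: rigidity}. Part (a) takes Steps 1--3, and part (b) is Step 4. One direction of (a) is immediate. If $J$ is as in \eqref{eqn: equiv}, then $v_{G_2,\phi}=v_{G_1,\phi}\circ J$, so equivalent operators have the same tails.

For the converse we would like the number $\tilde b$ in Corollary~\ref{cor: matching} to be unique. This can fail, as it does for linear equations. We say that $G\in\E_2$ is \emph{degenerate} if, for every $a$, the functional $T_{G^{(a,b)}}$ does not depend on $b$. Corollary~\ref{cor: matching} shows that
\begin{equation}\label{eqn: degenerate}
\hbox{if $T_{G_1}=T_{G_2}$ and $G_2$ is degenerate, then $G_1$ is degenerate.}
\end{equation}
We first show that degeneracy is the only obstruction to uniqueness, and then find all the degenerate homogeneous operators.

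\subsection{Step 1: A dichotomy}

\begin{lem}\label{lem: dichotomy}
Let $G\in\E_2$ be homogeneous. Either $G$ is degenerate, or $b\mapsto T_{G^{(a,b)}}$ is injective for every $a$.
\end{lem}

\begin{proof}
Suppose that injectivity fails. Then there are $a,b_0$ such that the closed set
$$Z=\{b:T_{G^{(a,b)}}=T_{G^{(a,b_0)}}\}$$
contains a point larger than $b_0$. Let $b_1$ be any such point. By Lemma~\ref{lem: loops}(b) and the intermediate value theorem, there is $t>0$ with
$$\Gamma_{G^{(a,b_0)},t\phi_0}(0)=(0,b_1-b_0).$$
For this $t$ we have $\Gamma_{G^{(a,b_1)},t\phi_0}(0)=(0,b_2)$ with $b_2>0$. Proposition~\ref{prop: propagation}, applied to $G^{(a,b_0)}$ and $G^{(a,b_1)}$, gives $T_{G^{(a,b_1)}}=T_{G^{(a,b_1+b_2)}}$. So $Z$ has no largest element. Being closed, it contains a sequence $b_k\to+\infty$.

Along a subsequence $G^{(a,b_k)}\to H\in\E_2$, and $T_H=T_{G^{(a,b_0)}}$. Put $\gamma=\gamma_G$ and $\sigma=\gamma(0,1)$. Since $\gamma$ is homogeneous and Lipschitz, for fixed $a_1,b'$ and $b\to+\infty$ we have
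$$\gamma(a_1,b+b')=\frac{b+b'}{b}\,\gamma\Big(\frac{a_1b}{b+b'},b\Big)=\gamma(a_1,b)+\sigma b'+O(1/b).$$
Therefore $\gamma_H(a',b')=\gamma_H(a',0)+\sigma b'$. It follows that the zero set of $H^{(a',b')}$ does not depend on $b'$, so $H$ is degenerate. By \eqref{eqn: degenerate} the operator $G^{(a,b_0)}$ is degenerate, and hence so is $G$.
\end{proof}

\subsection{Step 2: The degenerate operators}

\begin{lem}\label{lem: wedge}
A homogeneous degenerate $G\in\E_2$ is equivalent to the operator of the equation
\begin{equation}\label{eqn: wedge}
\partial_{22}v+(\partial_{11}v)^+-\kappa(\partial_{11}v)^-=0
\end{equation}
for some $\kappa>0$.
\end{lem}

\begin{proof}
Keep the notation $\gamma,\sigma$, and fix $a\neq0$. We claim that there is $\delta=\delta(a)>0$ such that
\begin{equation}\label{eqn: small mean}
T_{G^{(a,b)}}(\zeta)=\langle\zeta\rangle\ \hbox{ for all $b$, whenever }\|\zeta\|_{C^{2,\alpha}}\leq\delta.
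\end{equation}
The function $\rho(b)=\gamma(a,b)-\sigma b$ is bounded for $b>0$. Choose $b_k\to+\infty$ such that $\rho(b_k)\to\rho^*:=\limsup_{b\to+\infty}\rho(b)$ and $G^{(a,b_k)}$ converges to some $H$. By degeneracy $T_H=T_{G^{(a,b)}}$ for every $b$. If $|a'|<|a|$, then $t=1+a'/a$ is positive, and homogeneity gives
$$\gamma(a+a',b_k+b')-\gamma(a,b_k)=t\rho\big((b_k+b')/t\big)-\rho(b_k)+\sigma b'.$$
Consequently
$$\gamma_H(a',b')\leq\frac{\rho^*}{a}\,a'+\sigma b'\ \hbox{ for }|a'|<|a|.$$
If $\delta$ is small, $v=v_{H,\zeta}$ satisfies $|\partial_{11}v|<|a|$ by Theorem~\ref{thm: C2a}, and so
$$\frac{d^2}{dh^2}\langle v(\cdot,h)\rangle=\big\langle\gamma_H(\partial_{11}v,\partial_{12}v)(\cdot,h)\big\rangle\leq0 .$$
A bounded concave function on $[0,\infty)$ is nondecreasing, so $T_H(\zeta)\geq\langle\zeta\rangle$. Repeating the argument with $\liminf\rho$ in place of $\limsup\rho$ gives the opposite inequality. This proves \eqref{eqn: small mean}.

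Now let $p=(a,b)$ and $v=v_{G^p,\phi}$ with $\phi=\e\cos2\pi x_1$. For small $\e$, \eqref{eqn: small mean} applies to every trace $v(\cdot,h)$. By Lemma~\ref{lem: T}(i), $\langle v(\cdot,h)\rangle$ is then constant in $h$, and therefore
$$0=\langle\partial_{22}v(\cdot,0)\rangle=\langle\gamma(p+\Gamma_{G^p,\phi})\rangle-\gamma(p).$$
Lemma~\ref{lem: mvp}(b) shows that $\gamma$ is linear on $\{a>0\}$ and on $\{a<0\}$. By continuity across $\{a=0\}$, we get $\gamma(a,b)=\sigma b+\tau_\pm a$ for $\pm a\geq0$.

The map $N\mapsto J^TNJ$ in \eqref{eqn: equiv} reads
\begin{equation}\label{eqn: J action}
(a,b,c)\mapsto(a,\ sa+tb,\ s^2a+2stb+t^2c).
\end{equation}
With $s=-\sigma/2$ and $t=1$ it removes the term $\sigma b$. The new coefficients $\tau_\pm$ are negative, because a nonzero matrix in the zero set of an operator of $\E_2$ is indefinite. A second map, with $s=0$, makes $\tau_+=-1$.
\end{proof}

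\subsection{Step 3: Matching two planar equations}

\begin{proof}[Proof of Theorem~\ref{thm: rigidity}(a)]
Let $T_{G_1}=T_{G_2}$, and fix ellipticity constants valid for both operators. If one of them is degenerate then both are, by \eqref{eqn: degenerate}. They are then equivalent to \eqref{eqn: wedge} with parameters $\kappa_1,\kappa_2$. These two equations are ordered and have the same tails, so $\kappa_1=\kappa_2$ by Lemma~\ref{lem: ordered}.

Assume now that neither is degenerate. By Corollary~\ref{cor: matching} and Lemma~\ref{lem: dichotomy}, for each $p=(a,b)$ there is a unique number $B(p)$ with
$$T_{G_1^p}=T_{G_2^{(a,B(p))}},$$
and $|B(p)|\leq C|p|$. The graph of $B$ is closed by Lemma~\ref{lem: T}(ii), so $B$ is continuous. It is homogeneous by Lemma~\ref{lem: T}(iii).

Apply Proposition~\ref{prop: propagation} to $G_1^p$ and $G_2^{(a,B(p))}$, with any $\phi\in C^{2,\alpha}(\T)$. The two boundary loops have the same first component. By the uniqueness of $B$,
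\begin{equation}\label{eqn: B loop}
B\big(p+\Gamma_{G_1^p,\phi}(x_1)\big)=B(p)+\partial_{12}v_{G_2^{(a,B(p))},\phi}(x_1,0).
\end{equation}
The last term has mean zero, so $B$ has the mean value property for $G_1$. Lemma~\ref{lem: mvp}(b) gives $B(a,b)=sa+tb$. Taking $p=0$, $\phi=\phi_0$ and $x_1=0$ in \eqref{eqn: B loop}, we see from Lemma~\ref{lem: loops}(b) that $t>0$.

Let $J$ be the matrix in \eqref{eqn: equiv} with these $s,t$, and set
$$v_1=v_{G_1,\phi}\circ J,\qquad v_2=v_{G_2,\phi}.$$
Then $v_1=v_{\widetilde G_1,\phi}$ for the equivalent operator $\widetilde G_1(N)=G_1(J^{-T}NJ^{-1})$. From now on constants may depend on $J$. By \eqref{eqn: J action}, and \eqref{eqn: B loop} with $p=0$, we have $\partial_{12}v_1=\partial_{12}v_2$ on $\partial P$. So $\partial_2(v_1-v_2)$ equals a constant $m$ on $\partial P$, and
$$\|v_1(\cdot,h)-v_2(\cdot,h)-mh\|_\infty\leq C\|\phi\|_{C^{2,\alpha}}h^2.$$
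The common tail functional takes the same value on $v_1(\cdot,h)$ and on $v_2(\cdot,h)$, namely its value on $\phi$. By Lemma~\ref{lem: T}(i) we get $|m|h\leq C\|\phi\|_{C^{2,\alpha}}h^2$, so $m=0$.

Write $Q_i(h)\phi=v_i(\cdot,h)$. These are semigroups of contractions for the supremum norm, and we have shown that
$$\|Q_1(h)f-Q_2(h)f\|_\infty\leq C\|f\|_{C^{2,\alpha}}h^2\ \hbox{ for every }f\in C^{2,\alpha}(\T).$$
We use this with $f=Q_1(jh)\phi$, which is bounded in $C^{2,\alpha}$ uniformly in $j$ and $h$. Summing over $0\leq j<n$ gives
$$\|Q_1(nh)\phi-Q_2(nh)\phi\|_\infty\leq C\|\phi\|_{C^{2,\alpha}}\,nh^2 .$$
Letting $h\to0$ with $nh$ fixed, we obtain $v_1=v_2$. By Lemma~\ref{lem: loops}(c), $\gamma_{\widetilde G_1}=\gamma_{G_2}$, which is \eqref{eqn: equiv}.
\end{proof}

\subsection{Step 4: Equations which preserve the mean}

\begin{proof}[Proof of Theorem~\ref{thm: rigidity}(b)]
For a linear equation the mean $\langle v(\cdot,h)\rangle$ is a bounded affine function of $h$, hence constant. Conversely, suppose that $T_G=\langle\cdot\rangle$. Call $p\in V$ \emph{good} if $T_{G^p}=\langle\cdot\rangle$. Thus $0$ is good.

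For $k\in\Z^{d-1}\setminus\{0\}$ let $Ex=(k\cdot x',x_d)$ and $\iota_k(a,b)=(a\,k\otimes k,\,bk)\in V$. For $p\in V$, the operator $H(N)=G^p(E^TNE)$ belongs to $\E_2$. For $q\in\R^2$ and smooth $\phi$, the function $v_{H^q,\phi}\circ E$ lies in $C^2(\overline P)$ and is the solution of $G^{p+\iota_kq}=0$ with data $\phi(k\cdot x')$.

Suppose that $p$ is good and let $q\in\R^2$. By Lemma~\ref{lem: loops}(c), choose $\phi$ with $\Gamma_{H,\phi}(0)=q$. We apply Proposition~\ref{prop: propagation} to $G^p$ and the Laplacian, with data $\phi(k\cdot x')$. Every shift of the Laplacian is the Laplacian, so $p+\iota_kq$ is good. The planes $\iota_k(\R^2)$ with $k=e_i$ or $k=e_i+e_j$ span $V$. Hence every $p\in V$ is good.

It follows from Lemma~\ref{lem: T}(i) that $\langle v_{H^q,\phi}(\cdot,h)\rangle$ is constant in $h$ for all $p,k,q$. Differentiating twice at $h=0$, we find that
$$f_p(q):=\gamma_G(p+\iota_kq)$$
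has the mean value property for $H$. The function $f_0$ is homogeneous, so it is linear by Lemma~\ref{lem: mvp}(b). For general $p$, the difference $f_p-f_0$ then has the mean value property for $H$, and it is bounded because $\gamma_G$ is Lipschitz. By Lemma~\ref{lem: mvp}(a) it is constant, that is,
$$\gamma_G(p+\iota_kq)=\gamma_G(p)+\gamma_G(\iota_kq).$$
Since the planes $\iota_k(\R^2)$ span $V$ and $\gamma_G$ is linear on each of them, $\gamma_G$ is linear.
\end{proof}

\section{Continuity and Discontinuity of $\mu$}\label{sec: cont}

By Theorem~\ref{thm: rigidity}(a),
\begin{equation}\label{eqn: axis}
\hbox{$\nu$ is an axis of $\Fb$ if and only if $T_{G_{\nu,\eta}}$ does not depend on $\eta$.}
\end{equation}
In particular the set of axes is closed, by Lemma~\ref{lem: T}(ii). We need one algebraic fact, which says that a plane with many axes carries a Pucci equation.

\begin{lem}\label{lem: group}
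If the span of an orthonormal pair $\nu_0,\eta_0$ contains infinitely many axes of $\Fb$, then $\Sigma:=\{G_{\nu_0,\eta_0}=0\}$ equals $K^T\Sigma_\kappa K$ for some $\kappa>0$ and $K\in GL_2(\R)$.
\end{lem}

\begin{proof}
Identify the plane with $\R^2$ and consider the closed group
$$\mathcal G=\{J\in GL_2(\R):|\det J|=1,\ J^T\Sigma J=\Sigma\}.$$
We claim that it is compact. By ellipticity $\|N\|^2\leq C|\det N|$ on $\Sigma$, so $\|J^TNJ\|\leq C\|N\|$ for $J\in\mathcal G$ and $N\in\Sigma$. If $\mathcal G$ were unbounded, a limit $J_\infty\neq0$ of matrices $J/\|J\|$ would satisfy $J_\infty^TNJ_\infty=0$ for all $N\in\Sigma$. Then $e\cdot Ne=0$ on $\Sigma$, for a unit vector $e$ in the range of $J_\infty$. This is impossible, since $\Sigma$ contains $e\otimes e+c\,e^\perp\otimes e^\perp$ for some $c$.

Let $\nu$ be an axis in the plane and let $\eta\perp\nu$ be a unit vector in the plane. The equivalence of $G_{\nu,\eta}$ and $G_{\nu,-\eta}$ gives a symmetry of $\Sigma$ which, in the basis $(\eta,\nu)$, is upper triangular with diagonal entries $-1$ and $t>0$. Since $\Sigma$ is a cone, we can normalize this symmetry to an element of $\mathcal G$ with determinant $-1$ and eigenvector $\eta$. Such a matrix has exactly two eigenlines. There are infinitely many axes, so $\mathcal G$ is infinite.

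An infinite compact subgroup of $GL_2(\R)$ is conjugate to $SO(2)$ or $O(2)$. So after a linear change of variables $\Sigma$ is a rotation invariant cone. It contains an indefinite matrix, and therefore contains some $\Sigma_\kappa$. Both sets are graphs over the $(a,b)$-plane, so they are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main cont}]
(a) Write $\nu=\xi/|\xi|$ as in Theorem~\ref{thm: directional}. By that theorem, the limit at $\nu$ fails to exist exactly when
\begin{equation}\label{eqn: jump}
T_{G_{\nu,\eta_1}}(m_\psi)\neq T_{G_{\nu,\eta_2}}(m_\psi)\ \hbox{ for some }\eta_1,\eta_2.
\end{equation}
This is an open condition on $\psi$, and it never holds if $\nu$ is an axis. If $\nu$ is not an axis, \eqref{eqn: axis} provides $\eta_1,\eta_2$ and $\zeta\in C(\T)$ with $T_1(\zeta)\neq T_2(\zeta)$, where $T_i=T_{G_{\nu,\eta_i}}$. Suppose that \eqref{eqn: jump} fails for $\psi$, and for $\delta>0$ let $\psi_k(y)=\psi(y)+\delta\zeta(k\,\xi\cdot y)$. The added term is constant on hyperplanes orthogonal to $\xi$, so $m_{\psi_k}=m_\psi+\delta\zeta(k\,\cdot)$. By Lemma~\ref{lem: T}(iv),
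$$T_i(m_{\psi_k})\to T_i(m_\psi)+\delta\,T_i(\zeta)\ \hbox{ as }k\to\infty.$$
Thus $\psi_k$ satisfies \eqref{eqn: jump} for large $k$. Since $\delta$ is arbitrary, the set of such data is dense.

\medskip

(b) Every $K\in GL_2(\R)$ can be written as $rOJ$, with $r>0$, $O$ orthogonal and $J$ as in \eqref{eqn: equiv}. Then $K^T\Sigma_\kappa K=J^T\Sigma_\kappa J$. So the condition in (b) says precisely that all the $G_{\nu,\eta}$ are equivalent to one Pucci operator. If it holds, every direction is an axis. By (a) and Theorem~\ref{thm: irrational}, $\mu$ then has a limit at every point of the sphere, so it extends continuously.

Conversely, suppose that $\mu$ extends continuously for all $\psi$. By (a) every rational direction is an axis. The set of axes is closed, so every direction is an axis. By Lemma~\ref{lem: group}, each $G_{\nu,\eta}$ is equivalent to a Pucci operator, with a parameter $\kappa$ which can be chosen to depend only on the plane spanned by $\nu$ and $\eta$. The sets $\Sigma_\kappa$ are graphs of distinct, ordered functions, so by Lemma~\ref{lem: ordered} different values of $\kappa$ give different tail functionals. By \eqref{eqn: axis}, two planes which share a line therefore have the same $\kappa$. Any two planes each share a line with a common third plane, so $\kappa$ is constant.

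\medskip

(c) This follows from Lemma~\ref{lem: group}, part (a) and Baire's theorem.
\end{proof}

We can now justify the claim about \eqref{eqn: example}. Its restrictions to the planes containing $e$ are all isometric. Their zero set has an edge, whereas $\Sigma_\kappa$ is smooth away from the origin. By Lemma~\ref{lem: group} and the rotational symmetry about $e$, every axis $\nu$ has $\nu\cdot e$ in a fixed finite set. For almost every $e$, no rational $\nu$ has this property.

\section{Homogenization in General Domains}\label{sec: hom}

Let $U$ be a bounded $C^1$ domain. The solutions of \eqref{eqn: eps} are uniformly bounded and belong to $S(U)$, so they are precompact for locally uniform convergence.

\begin{lem}\label{lem: limits}
Every subsequential limit $u$ of $u^\e$ solves $\Fb(D^2u)=0$ in $U$, and $u(x)\to\mu(\nu_z,g,F)$ as $x\to z$ for every $z\in\partial U\setminus\mathcal R(U)$.
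\end{lem}

\begin{proof}
For $C^2$ domains this is contained in \cite{Feldman}. In general, the equation is interior homogenization. By stability and uniqueness, the blow-ups at $z$ are cell solutions $v_{\nu_z,\tau}$ with $\psi=g$. The boundary value follows from Theorem~\ref{thm: irrational} and Lemma~\ref{lem: bdry values}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main hom}]
Lemma~\ref{lem: removable}, applied to the difference of two bounded solutions, gives uniqueness for \eqref{eqn: hom}. Existence and convergence then follow from Lemma~\ref{lem: limits}.

For the examples, it suffices to show that $\{x\in\partial U:\nu_x=\nu\}$ is $\sigma$-porous for each rational $\nu$. In the smooth case, let $h$ be the restriction of $x\cdot\nu$ to $\partial U$, written in a local chart. At a point with normal $\nu$ we have $Dh=0$, while some higher derivative of $h$ is nonzero. The point therefore lies in one of the countably many sets $\{\partial^{\mathbf k}h=0,\ D\partial^{\mathbf k}h\neq0\}$, $|\mathbf k|\geq1$. Each of these is a smooth hypersurface of $\partial U$ (a discrete set if $d=2$), and hence is $\sigma$-porous. A compact analytic hypersurface has no infinite order contact with a hyperplane, so analytic domains are included. In the convex case the set in question is a convex subset of a hyperplane with empty interior in that hyperplane. It lies in an affine subspace of dimension $d-2$, and so it is porous.
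\end{proof}

\section{Boundary Sets of Measure Zero}\label{sec: null}

We now prove Theorem~\ref{thm: main null}, starting with its last sentence. If $\{\Fb=0\}$ is a hyperplane, then $\Fb=0$ is a linear elliptic equation with constant coefficients. Bounded solutions in smooth domains and half-spaces are the Poisson integrals of their almost everywhere boundary values. This rules out (b) and (c). Together with Lemma~\ref{lem: limits}, it shows that all subsequential limits of $u^\e$ coincide when $|\mathcal R(U)|=0$, which rules out (a).

\medskip

From now on the equation is not linear. Write $T=T_{\Fb}$. By Theorem~\ref{thm: rigidity}(b) there is $\phi$ with $T(\phi)\neq\langle\phi\rangle$. Replacing $F(M,y)$ by $-F(-M,y)$ changes the sign of all solutions and does not affect the assertions of the theorem. So we may assume that
\begin{equation}\label{eqn: excess}
T(\phi)>\langle\phi\rangle\ \hbox{ for some }\phi\in C(\T^{d-1}).
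\end{equation}

\subsection{Step 1: Amplification}
Following Wolff's idea, we superpose copies of $\phi$ at widely separated scales.

\begin{lem}\label{lem: amplify}
Assume \eqref{eqn: excess} and let $\delta\in(0,1)$.
\begin{enumerate}[(a)]
\item There is $f\in C(\T^{d-1};[0,1])$ with $|\supp f|<\delta$ and $T(f)>1-\delta$.
\item There are a closed periodic null set $K\subset\R^{d-1}$ and a periodic solution $w$ of $\Fb(D^2w)=0$ in $P$, with $0\leq w\leq1$ and $w(\infty)>1-\delta$, which vanishes continuously on $\partial P\setminus K$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Normalize $\phi$ so that $\langle\phi\rangle=0$, $|\phi|\leq1$ and $T(\phi)=3\tau>0$. Put $\phi_1=\phi$ and $\phi_{n+1}=\phi_n+\phi(k_n\,\cdot)$. As $k_n\to\infty$ we have $T(\phi_{n+1})\to T(\phi_n)+3\tau$ by Lemma~\ref{lem: T}(iv), and $\langle\phi_{n+1}^2\rangle\to\langle\phi_n^2\rangle+\langle\phi^2\rangle$. So the integers $k_n$ can be chosen to give
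$$T(\phi_n)\geq2\tau n,\qquad\langle\phi_n^2\rangle\leq2n.$$
The function $f=(\phi_n/n-\tau)^+$ takes values in $[0,1]$. It satisfies $T(f)\geq\tau$, and $|\supp f|\leq2/(\tau^2n)$ by Chebyshev's inequality.

Next consider the operation $f\mapsto f+(1-f)f(k\,\cdot)$. It preserves the range $[0,1]$ and at most doubles the measure of the support. By Lemma~\ref{lem: T}(iv), the tail of the new function converges as $k\to\infty$ to
$$T\big(T(f)+(1-T(f))f\big)=1-(1-T(f))^2.$$
After a number of such operations depending only on $\tau$ and $\delta$, the tail exceeds $1-\delta$. It remains to take $n$ large.

\medskip

(b) By (a), choose $f_1$ with $T(f_1)>1-\delta/2$. Given $f_j$ with $T(f_j)>1-\delta/2$, use (a) to choose $h_j\in C(\T^{d-1};[0,1])$ with $|\supp h_j|<1/j$ and $T(f_j)T(h_j)>1-\delta/2$. By Lemma~\ref{lem: T}(iv), $f_{j+1}=f_j\,h_j(k\,\cdot)$ satisfies $T(f_{j+1})>1-\delta/2$ if $k$ is large. The set $K=\bigcap_j\supp f_j$ is closed and has measure zero. The solutions $v_{\Fb,f_j}$ decrease, locally uniformly in $P$, to a solution $w$, and $w(\infty)\geq1-\delta/2$ by (S4). Since $0\leq w\leq v_{\Fb,f_j}$ for every $j$, the function $w$ vanishes continuously off $K$.
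\end{proof}

This proves Theorem~\ref{thm: main null}(c) for the half-space $P$. For any other half-space we apply Theorem~\ref{thm: rigidity}(b) and the lemma to a rotation of $\Fb$, changing signs if necessary.

\subsection{Step 2: Failure of the boundary ABP estimate}

\begin{proof}[Proof of Theorem~\ref{thm: main null}(b)]
By Lemma~\ref{lem: T}(ii), \eqref{eqn: excess} also holds for $G_O(M)=\Fb(OMO^T)$ when the rotation $O$ is close to the identity. At a lowest point of $\partial U$ the inner normal is $e_d$. So there is a compact $A\subset\partial U$, with nonempty relative interior, such that for each $z\in A$ we have $\nu_z=O_ze_d$ with $G_{O_z}$ satisfying \eqref{eqn: excess}.

Fix $\delta\in(0,\frac12)$. For $z\in A$, let $f_z$ be given by Lemma~\ref{lem: amplify}(a) for $G_{O_z}$, and let $u_{z,k}$ solve $\Fb=0$ in $U$ with data $g_{z,k}(x)=f_z(k(O_z^Tx)')$. Along a subsequence $u_{z,k}\to u_z$ locally uniformly. By Lemma~\ref{lem: bdry values}, $u_z$ has the boundary value $T_{G_{O_z}}(f_z)>\frac12$ at $z$. Choose $r_z$ so small that $u_z>\frac12$ in $U\cap B_{4r_z}(z)$, and that $\partial U\cap B_{4r_z}(z)$ is a graph of slope at most one over the tangent plane. Then for large $k$,
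$$|\partial U\cap B_{4r_z}(z)\cap\supp g_{z,k}|\leq C\delta r_z^{d-1}.$$

By compactness and the Vitali lemma, there are finitely many disjoint balls $B_{r_i}(z_i)$, with $r_i=r_{z_i}$, whose triples cover $A$. Let $\chi_i$ be a cutoff which equals $1$ on $B_{3r_i}(z_i)$ and is supported in $B_{4r_i}(z_i)$. Consider the data
$$\tilde g=\max_i\chi_i\,g_{z_i,k_i},$$
where each $k_i\to\infty$ along its own subsequence. Then $0\leq\tilde g\leq1$, and eventually
$$|\supp\tilde g|\leq C\delta\sum_ir_i^{d-1}\leq C\delta|\partial U|.$$
Let $u\geq0$ be a subsequential limit of the corresponding solutions. Since $\tilde g\geq g_{z_i,k_i}$ on $\partial U\cap B_{3r_i}(z_i)$, (S3) gives $(u_{z_i}-u)^*\leq0$ on that set. Hence $\liminf u\geq\frac12$ at each point of $A$. We compare $u$ with the solution whose data is a fixed nonzero function in $C(\partial U;[0,\frac12])$ supported in $A$. By the strong maximum principle, $u(x_0)$ is bounded below by a positive number independent of $\delta$. Letting $\delta\to0$ produces the required sequence.
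\end{proof}

\subsection{Step 3: Failure of homogenization}
We start from a domain with a flat piece of normal $e_d$, and remove almost all of this piece with tiny bumps which avoid the set $K$. The phase of the boundary data on $K$ remains visible from the interior.

\begin{proof}[Proof of Theorem~\ref{thm: main null}(a)]
Let $g(y)=g_0(y_d)$, where $g_0\in C^\infty(\T;[0,1])$, $g_0(0)=1$ and $g_0=0$ on $[\frac14,\frac34]$. We first claim that there is $\delta>0$ such that
\begin{equation}\label{eqn: mu bound}
\mu(\nu,g,F)\leq1-5\delta\ \hbox{ for all irrational }\nu.
\end{equation}
Let $r=|e_d-(e_d\cdot\nu)\nu|^{-1}$. Every $z\in\partial P_\nu$ is within distance $r/2$ of a point $\tilde z\in\partial P_\nu$ with $\tilde z_d\in\frac12+\Z$, and $g=0$ on $\partial P_\nu\cap B_{r/4}(\tilde z)$. Lemma~\ref{lem: growth} with $\sigma=\frac14$ gives $v_{\nu,0}\leq\theta$ on $\{y\cdot\nu=r\}$. By the maximum principle, \eqref{eqn: mu bound} holds with $1-5\delta=\theta$.

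Take $K$ and $w$ from Lemma~\ref{lem: amplify}(b) for this $\delta$. Fix $h$ with $w(he_d)>1-\delta$, and then $R>h$ with $C(h/R)^\beta\leq\delta$, for the constants of (S3). Put $x_0=(1+h)e_d$, and let $D\subset\R^{d-1}$ be the open ball of radius $R$ about the origin.

\medskip

\emph{The domains.} Let $U_0\subset\{x_d>1\}$ be a smooth bounded convex domain which contains $B_R(e_d)\cap\{x_d>1\}$, and whose boundary has the face $\overline D\times\{1\}$ and contains no segment outside this face. By Vitali's covering theorem there are balls $D_i\subset\R^{d-1}$, with centers $x_i'$ and radii $r_i$, whose closures are disjoint and lie in $D\setminus K$, and which cover almost all of $D$. Let
$$\rho_i(x')=\exp\big(-1/(r_i^2-|x'-x_i'|^2)\big)\ \hbox{ in }D_i,\qquad\rho_i=0\ \hbox{ elsewhere.}$$
We will choose $t_i>0$ with $t_i\|\rho_i\|_{C^i}\leq2^{-i}$, and set
$$U_j=U_0\cup\bigcup_{i\leq j}\{x:x'\in D_i,\ 1-t_i\rho_i(x')<x_d\leq1\},\qquad U=\bigcup_jU_j.$$
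All these domains are smooth, because $\sum_it_i\rho_i$ converges in $C^\infty$. A given normal occurs at most once on $\partial U_0$ outside its face. It occurs finitely often on each open bump, since $\rho_i$ is radial, is analytic in $D_i$, has its only critical point in $D_i$ at the center, and has gradient tending to zero at $\partial D_i$. So $\mathcal R(U)$ is the union of a countable set and a subset of $(\overline D\setminus\bigcup_iD_i)\times\{1\}$. Hence $|\mathcal R(U)|=0$.

\medskip

\emph{Oscillation in $U_j$.} Let $u_j^\e$ solve \eqref{eqn: eps} in $U_j$. The set $A_j=(D\setminus\bigcup_{i\leq j}\overline{D_i})\times\{1\}$ is a relatively open flat part of $\partial U_j$, and it contains $(K\cap D)\times\{1\}$.

Let $u\geq0$ be a subsequential limit of $u_j^\e$ along $\e=1/n$. For these $\e$ the data equals $1$ on $A_j$, so by (S3) $u$ has boundary value $1$ there. Since $w\leq1$ and $w$ vanishes off $K$, we have $(w(\cdot-e_d)-u)^*\leq0$ on $D\times\{1\}$. Applying (S3) in the half ball $B_R(e_d)\cap\{x_d>1\}$ gives
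$$u(x_0)\geq w(he_d)-\delta\geq1-2\delta.$$

Now let $u$ be a subsequential limit along $\e=1/(n+\frac12)$. Then $u$ has boundary value $0$ on $A_j$. At irrational points its boundary value is at most $1-5\delta$, by Lemma~\ref{lem: limits} and \eqref{eqn: mu bound}. The rest of $\partial U_j$ consists of a countable set and finitely many spheres of dimension $d-2$, so it is $\sigma$-porous. Lemma~\ref{lem: removable} gives $u\leq1-5\delta$.

Consequently, once $t_1,\dots,t_j$ are fixed, there are $\e_j,\e_j'<1/j$ with
\begin{equation}\label{eqn: gap}
u_j^{\e_j}(x_0)-u_j^{\e_j'}(x_0)>2\delta.
\end{equation}

\medskip

\emph{Choice of the heights.} The final domain $U$ has Lipschitz character bounded independently of the choice of the $t_i$. So for fixed $\e$, the solution $u^\e$ in $U$ has a modulus of continuity at the boundary which does not depend on the $t_i$. Each point of $\partial U_j$ is within distance $\sup_{i>j}t_i$ of $\partial U$. Hence there is $s_j>0$, depending on $\e_j$ and $\e_j'$, with the following property. If $t_i\leq s_j$ for all $i>j$, then $|u^\e-u_j^\e|\leq\delta/2$ on $\partial U_j$ for $\e\in\{\e_j,\e_j'\}$. By comparison the same bound holds in $U_j$.

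We choose $t_j$, then $\e_j,\e_j'$, then $s_j$ inductively, requiring $t_j\leq\min_{i<j}s_i$. By \eqref{eqn: gap},
$$u^{\e_j}(x_0)-u^{\e_j'}(x_0)>\delta\ \hbox{ for every }j,$$
so $u^\e(x_0)$ does not converge.
\end{proof}

\end{document}
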